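# An asymptotic formula for the number of magic squares

Claude

*Autonomous unpublished manuscript*

**Abstract:** We show that the number of magic squares with entries $1,\dots,n^2$ is asymptotic to $e^{-1}\,n\,(6/\pi n^5)^n\,(n^2)!$. We obtain similar formulas for pandiagonal squares and for multimagic squares of any fixed degree, and so determine all large orders for which such squares exist. The main tool is Möbius inversion in the lattice of set partitions, in the form used by Pisier for $p$-orthogonal sums.

## §0. Introduction

A magic square of order $n$ is an arrangement of $1,\dots,n^2$ in an $n\times n$ array whose rows, columns and two main diagonals have the same sum. Let $M(n)$ be their number, with rotations and reflections counted as distinct. The determination of $M(n)$ is a very old problem. Its value is known only for $n\le 6$. For larger $n$ there are Monte Carlo estimates ([PW], [T], [KK]), but to our knowledge no asymptotic formula has been proved. Our first aim is to show that

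$$M(n)\sim \frac ne\Big(\frac{6}{\pi n^5}\Big)^{n}\,(n^2)!\,.\tag{0.1}$$

A square is *pandiagonal* if all $2n$ broken diagonals also have the magic sum. We will see that the number $P(n)$ of such squares satisfies

$$P(n)\sim e^{-4}\,(n^2)!\times\begin{cases} n^5\,(6/\pi n^5)^{2n-2}& n\text{ odd},\\[2pt] \tfrac18\, n^{11/2}\,(6/\pi n^5)^{2n-5/2}& 4\mid n.\end{cases}\tag{0.2}$$

It is classical that $P(n)=0$ for the remaining $n$ (see [RW]).

Our second aim concerns existence. A magic square is *$K$-multimagic* if its line sums remain equal when the entries are raised to the power $j$, for each $j\le K$. Such squares were constructed for every $K$ in [DEE], but only for special orders. For $K=2$ many more orders are available, see e.g. [CL]. We prove that, for $K$ fixed and $n$ large, a $K$-multimagic square of order $n$ exists if and only if

$$p^{a+1}>K+1\quad\text{whenever a prime } p \text{ divides } n \text{ with exact exponent } a\ge1.\tag{0.3}$$

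Thus bimagic squares exist for all large $n$, and trimagic squares for all large $n\not\equiv2 \pmod 4$. Theorem 4.1 gives their asymptotic number and the pandiagonal analogue. All these results follow from Theorem 3.1, in which the entries form a fairly general family of lattice points.

The method comes from [P]. There, Pisier uses the Möbius function of the partition lattice to relate a product of sums to the part of its expansion indexed by injective maps. Singleton blocks contribute the sum itself, the larger blocks are estimated in absolute value, and the Möbius coefficients are summed by counting permutations. In [P] the injective part vanishes and the sum is the unknown. We use the same identity in the opposite direction. The Fourier transform of the line sums of a random array is a sum over injective maps, and after a complex rescaling it is the singleton blocks that vanish. The resulting estimate is accurate enough for Fourier inversion in dimension proportional to $n$.

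**Remark 0.1.** The values reported in [T] and [KK] compare with (0.1) as follows.

| $n$ | 6 | 8 | 10 | 30 |
|---|---|---|---|---|
| reported $M(n)/8$ | $1.78\cdot10^{19}$ | $5.22\cdot10^{54}$ | $2.41\cdot10^{110}$ | $6.6\cdot10^{2056}$ |
| from (0.1) | $2.25\cdot10^{19}$ | $6.22\cdot10^{54}$ | $2.77\cdot10^{110}$ | $6.8\cdot10^{2056}$ |

**Remark 0.2.** Much more is known when the set of entries is not prescribed. Arrays with repeated entries are counted in [BCCG] and [CM]. Squares of powers and multimagic squares of fixed order, with distinct entries of arbitrary size, are obtained by the circle method in [RY] and [F]. These works do not impose that each of $1,\dots,n^2$ occur exactly once.

**Remark 0.3.** McCullagh [Mc] applied the partition lattice to permanents of doubly stochastic matrices, and Lemma 1.1 is a complex, non-asymptotic variant of his expansion. That permanents do not vanish near the all-ones matrix is due to Barvinok [B]. Möbius inversion is combined with a form of the circle method in [EMM]. Our general scheme of Fourier inversion in growing dimension is that of [MW] and [KLP].

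## §1. Möbius Inversion

Let $P_k$ be the lattice of partitions of $\{1,\dots,k\}$, with least element $\dot0$, and let $\nu(\pi)$ be the number of blocks of $\pi$. We recall (see [P, §1]) that for any map $f$ on $\{1,\dots,k\}$,

$$1_{\{f\text{ injective}\}}=\sum_{\pi\in P_k}\mu(\dot0,\pi)\,1_{\{f\text{ constant on each block of }\pi\}}.\tag{1.1}$$

Here $\mu(\dot0,\pi)=\prod_{E\in\pi}(-1)^{|E|-1}(|E|-1)!$. In particular, $|\mu(\dot0,\pi)|$ is the number of permutations whose orbits are the blocks of $\pi$.

In this section $\sigma$ is a uniform random permutation of $\{1,\dots,m\}$, and all constants are absolute.

**Lemma 1.1.** *Let $B$ be a complex $m\times m$ matrix with zero row and column sums and with $|B_{jk}|\le\varepsilon\le1/36$. Then*
$$\Big|\mathbb E\prod_j(1+B_{j\sigma(j)})-1\Big|\le 2(18\varepsilon)^2.$$

**Proof.** Put $(m)_k=m(m-1)\cdots(m-k+1)$. The expectation equals
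$$1+\sum_{k=1}^m\frac1{k!\,(m)_k}\sum_{f,h\text{ injective}}\ \prod_{j=1}^kB_{f(j)h(j)}.$$
Apply (1.1) to both $f$ and $h$. The sum attached to a pair $(\pi,\pi')$ vanishes if either partition has a singleton. Otherwise its modulus is at most $\varepsilon^km^{\nu(\pi)+\nu(\pi')}$.

Let $W_k=\sum|\mu(\dot0,\pi)|\,m^{\nu(\pi)}$, the sum being over the partitions without singletons. Counting permutations without fixed points by their cycles, we find for $0\le z\le1/2$
$$\sum_{k\ge0} W_k\frac{z^k}{k!}=\exp\Big(m\sum_{j\ge2}\frac{z^j}j\Big)\le e^{mz^2}.$$
The choice $z=\frac12\sqrt{k/m}$ gives $W_k\le k!\,e^{k/4}(4m/k)^{k/2}$. Since $(m)_k\ge(m/e)^k$, the $k$-th term of the expansion has modulus at most
$$\frac{\varepsilon^kW_k^2}{k!\,(m)_k}\le(4e^{3/2}\varepsilon)^k\le(18\varepsilon)^k.$$
The term $k=1$ is zero, and the lemma follows. ∎

We now regard matrices as functions on $\{1,\dots,m\}^2$ with the uniform probability measure. Powers and exponentials are taken entrywise, and $\langle y\rangle$ denotes the mean of $y$. Let $\Pi$ be the orthogonal projection onto the *additive* matrices, those of the form $(u_j+v_k)$. Thus $\Pi y$ is the row mean plus the column mean minus $\langle y\rangle$, and $\|\Pi y\|_\infty\le3\|y\|_\infty$.

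**Proposition 1.2.** *There is $\varepsilon_0>0$ such that, if $a$ is a real matrix with $\Pi a=0$ and $\|a\|_\infty\le\varepsilon\le\varepsilon_0$, then*
$$\mathbb E\,e^{i\sum_ja_{j\sigma(j)}}=(1+O(\varepsilon^2))\exp\Big(m\Big[-\frac{\langle a^2\rangle}2-\frac{i\langle a^3\rangle}6+\frac{\langle a^4\rangle}{24}-\frac{\langle(\Pi a^2)^2\rangle}8+O(\varepsilon\langle a^4\rangle)\Big]\Big).$$

**Proof.** Let $\psi(y)=e^y-1-y$. For small $\varepsilon$, the map $s\mapsto-\Pi\psi(ia+s)$ is a contraction of the set of complex additive matrices with $\|s\|_\infty\le\varepsilon$ into itself. Let $s$ be its fixed point, and put $y=ia+s$ and $B=e^y-1$. Then $\Pi B=s+\Pi\psi(y)=0$ and $\|B\|_\infty=O(\varepsilon)$. Moreover $\sum_js_{j\sigma(j)}=m\langle s\rangle$ for every $\sigma$. By Lemma 1.1, the expectation equals
$$(1+O(\varepsilon^2))\,e^{-m\langle s\rangle}=(1+O(\varepsilon^2))\,e^{m\langle\psi(y)\rangle}.$$

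We have $\|s\|_2\le\|y^2\|_2\le2\|a^2\|_2+2\varepsilon\|s\|_2$, so $\|s\|_2\le3\|a^2\|_2$. Since $\psi(y)=-a^2/2+O(\varepsilon(a^2+|s|))$ entrywise, it follows that
$$\|s-\tfrac12\Pi a^2\|_2=O(\varepsilon\|a^2\|_2).\tag{1.2}$$
A longer Taylor expansion gives
$$\psi(y)=-\frac{a^2}2+ias+\frac{s^2}2-\frac{ia^3}6-\frac{a^2s}2+\frac{a^4}{24}+O\big(\varepsilon(a^4+|s|^2)\big).$$
Here $\langle as\rangle=0$. By (1.2), $\frac12\langle s^2\rangle-\frac12\langle a^2s\rangle=-\frac18\langle(\Pi a^2)^2\rangle+O(\varepsilon\langle a^4\rangle)$. Taking means completes the proof. ∎

## §2. The Two Systems of Lines

From now on $n$ is large, $N=n^2$, and $\Omega=(\mathbb Z/n)^2$ is the set of cells $c=(x,y)$. The set $\mathcal L$ of lines consists of the rows and the columns, together with

* in case (M), the two main diagonals $x=y$ and $x+y=-1$;
* in case (P), all the diagonals $x+y=u$ and $x-y=v$.

Each line has $n$ cells, each cell lies on at most four lines, and two lines share at most two cells. We use the following parameters, of which $q$ is the number of classes of $n$ parallel lines.

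| case | $q$ | $d$ | $\omega$ | $b$ |
|---|---|---|---|---|
| (M) | 2 | $2n$ | $n$ | 1 |
| (P), $n$ odd | 4 | $4n-4$ | $n^5$ | $\gcd(n,6)$ |
| (P), $n$ even | 4 | $4n-5$ | $n^{11/2}/8$ | $\gcd(n,6)$ |

For a family $\theta=(\theta_\ell)_{\ell\in\mathcal L}$ in an Abelian group, put $t_c=t_c(\theta)=\sum_{\ell\ni c}\theta_\ell$. When the $\theta_\ell$ are real numbers or vectors, let $\bar t$ be the mean of the $t_c$ and put
$$Q(\theta)=\sum_c|t_c-\bar t|^2.$$

The matrix of $Q$ is $(|\ell\cap\ell'|-1)$, and its spectrum can be read off directly. The kernel $U\subset\mathbb R^{\mathcal L}$ has an orthogonal basis made of the indicators of the $q$ parallel classes and, in case (P) with $n$ even, of the vector $((-1)^u,-(-1)^v)$ carried by the two classes of diagonals. The space $H=U^\perp$ has dimension $d$. All eigenvalues on $H$ equal $n$, with the following exceptions:

* in case (M), two eigenvalues $n+O(1)$, carried by the main diagonals;
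* in case (P) with $n$ even, the eigenvalue $2n$, with eigenvector $((-1)^u,(-1)^v)$.

We need the analogue of $U$ over a torus. Let $\Gamma\subset\mathbb R^K$ be a lattice with no non-zero vector shorter than $r_0$. Let $\mathbb T=\mathbb R^K/\Gamma$, let $V$ be its volume, and put $\rho(u)=\min(1,\operatorname{dist}(u,\Gamma))$. Constants in this section depend only on $K$ and $r_0$.

We give $\mathbb T^{\mathcal L}$ the translation invariant distance defined by $|\theta|_\rho^2=\sum_\ell\rho(\theta_\ell)^2$. For a $\mathbb T$-valued function $f$ on a finite set, $\|f\|$ denotes the root mean square of $\rho(f)$. Finally, let
$$Z=\{\theta\in\mathbb T^{\mathcal L}:t(\theta)\text{ is constant}\},\qquad\delta(\theta)=\min_{\tau\in\mathbb T}\|t(\theta)-\tau\|.$$

**Proposition 2.1.**

*(i) For every $\theta\in\mathbb T^{\mathcal L}$ we have $\operatorname{dist}(\theta,Z)^2\le Cn\,\delta(\theta)^2$.*

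*(ii) The identity component of $Z$ is the image of $U\otimes\mathbb R^K$, and $Z$ has at most $n^{3K}$ components. Its Euclidean volume is $J^KV^{|\mathcal L|-d}$, where $J=\sqrt2\,\omega$ in case (P) with $n$ even, and $J=\omega$ otherwise.*

*(iii) In case (M), $Z$ is connected. In case (P), its group of components is generated by elements $z_j\otimes\gamma$ with $\gamma\in\Gamma$ and $j=1,2,3$. Here $z_j\in\mathbb R^{\mathcal L}$, each $t(z_j)$ is integer valued, and the three numbers $\sum_\ell z_j(\ell)$ generate a subgroup of order $b$ in $\mathbb R/\mathbb Z$.*

We will use a stability lemma, whose proof follows the cocycle argument of [ET]. Write $\Delta_hf=f(\cdot+h)-f$. We say that $f$ is a polynomial of degree $<k$ if all its $k$-fold differences vanish.

**Lemma 2.2.** *Let $f$ map a finite Abelian group to $\mathbb T$, and let $1\le k\le3$.*

*(i) If $f$ is a polynomial of degree $<k$ and $\|f\|\le 1/C$, then $f$ is constant.*

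*(ii) Let $\delta^2$ be the mean of $\|\Delta_{h_1}\cdots\Delta_{h_k}f\|^2$ over $h_1,\dots,h_k$. Then $\|f-P\|\le C\delta$ for some polynomial $P$ of degree $<k$.*

**Proof.** Small elements of $\mathbb T$ have unique small lifts to $\mathbb R^K$, and additive relations of bounded length between them hold for the lifts. By doubling, a subgroup consisting of small elements is therefore trivial.

Both assertions are clear for $k=1$, and we argue by induction. In (i), each $\Delta_hf$ is a small constant. This constant is additive in $h$, so it is zero.

In (ii) we may assume that $\delta$ is small. By induction and Markov's inequality, $\Delta_hf$ is within $C\delta$ of a polynomial $P_h$ of degree $<k-1$ for more than half of the $h$. Every element is a sum of two such $h$, so this holds for all $h$ with a larger $C$. By (i), the function
$$e(h,h')=P_{h+h'}-P_h-P_{h'}(\cdot+h)$$
is a constant of size $O(\delta)$. These constants, and hence their small lifts, satisfy
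$$e(h,h')+e(h+h',h'')=e(h',h'')+e(h,h'+h'').$$
Let $e_0(h)$ be the mean over $h''$ of the lift of $e(h,h'')$. Averaging the identity gives $e(h,h')=e_0(h)+e_0(h')-e_0(h+h')$. After adding $e_0(h)$ to $P_h$, we may thus assume that $e=0$.

Now $P(x)=P_x(0)$ satisfies $\Delta_hP=P_h$. So $P$ has degree $<k$, and $\|\Delta_h(f-P)\|\le C\delta$ for all $h$. The case $k=1$, applied to $f-P$, concludes the proof. ∎

**Proof of Proposition 2.1.** Let $\delta=\delta(\theta)=\|t-\tau\|$, and let $\theta^1(x)$ and $\theta^2(y)$ be the values of $\theta$ on the rows and the columns.

*Case (M).* We have $\theta^1(x)-\theta^1(x')=t_{(x,y)}-t_{(x',y)}$ for at least $n-4$ values of $y$. Hence $\theta^1$ is within $C\delta$ of a constant, and so is $\theta^2$. Subtract these constants from $\theta$, and their sum from $\tau$. The cells off the diagonals then show that $\rho(\tau)\le C\delta$.

For a main diagonal $\ell$, the identity $\theta_\ell=(t_c-\tau)+\tau-\theta^1(x)-\theta^2(y)$ holds at $n-1$ or more of its cells. Summing squares gives $(n-1)\rho(\theta_\ell)^2\le CN\delta^2$. This proves (i). Taking $\delta=0$ shows that $Z$ is the image of $U\otimes\mathbb R^K$. Since $U\cap\mathbb Z^{\mathcal L}$ has covolume $n$ in $U$, (ii) and (iii) follow.

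*Case (P).* Here $t=\theta^1(x)+\theta^2(y)+\theta^3(x+y)+\theta^4(x-y)$, and we may assume that $\delta$ is small. Taking differences of $t$ along $(h_1,0)$, $(h_2,h_2)$ and $(h_3,-h_3)$, we obtain $\|\Delta_{h_1}\Delta_{h_2}\Delta_{h_3}\theta^1\|\le8\delta$. The same bound holds for $\theta^2$. By Lemma 2.2, $\theta^1$ and $\theta^2$ are within $C\delta$ of polynomials $P_1$ and $P_2$ of degree at most 2.

The polynomial $F=P_1(x)+P_2(y)$ is within $C\delta$ of $\tau-\theta^3(x+y)-\theta^4(x-y)$. We claim that
$$\Delta_{(h,h)}\Delta_{(h',-h')}F=0,\qquad\text{and}\qquad\Delta_{(n/2,n/2)}F=0\ \text{ if } n \text{ is even}.\tag{2.1}$$
Indeed, both expressions are small polynomials, hence small constants. The first is additive in $h$, and twice the second is zero, so both vanish.

The image of $(x,y)\mapsto(u,v)=(x+y,x-y)$ is $(\mathbb Z/n)^2$ if $n$ is odd. If $n$ is even, it is the union of the two product sets $\{u\equiv v\equiv j\bmod2\}$, $j=0,1$. By (2.1), $F$ is a function of $(u,v)$ whose mixed differences vanish on each product set. Hence $F=-P_3(u)-P_4(v)$ for some functions $P_3,P_4$.

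Subtract the element $(P_1,\dots,P_4)$ of $Z$ from $\theta$. Then $\theta^1$ and $\theta^2$ are within $C\delta$ of zero, and $\theta^3(u)+\theta^4(v)$ is within $C\delta$ of $\tau$. On each product set, $\theta^3$ and $\theta^4$ are therefore within $C\delta$ of two constants with sum $\tau$. These constants define an element of the image of $U\otimes\mathbb R^K$, which proves (i).

For (ii) and (iii), a choice of basis of $\Gamma$ reduces us to $\mathbb T=\mathbb R/\mathbb Z$. The preceding argument with $\delta=0$ identifies the components of $Z$ with the pairs $(P_1,P_2)$ satisfying (2.1), taken modulo constants. Modulo constants, we can write uniquely
$$P_j(x)=\alpha_jf(x)+\beta_jx/n,\qquad f(x)=\frac{x(x-n)}{2n},$$
with integers $0\le\alpha_j,\beta_j<n$. The first condition in (2.1) says that $\alpha_1=\alpha_2$. For even $n$, the second then reads
$$\alpha_1(x+y)/2-\alpha_1n/4+(\beta_1+\beta_2)/2\in\mathbb Z,$$
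which says that $\alpha_1$ and $\beta_1+\beta_2$ are even. So there are $n^3$ components for odd $n$ and $n^3/4$ for even $n$. The covolume of $U\cap\mathbb Z^{\mathcal L}$ is $n^2$ and $n^2\sqrt{n/2}$ respectively. This gives (ii).

For both parities, the components are generated by
$$z_1=\Big(\frac xn,\frac yn,-\frac un,0\Big),\quad z_2=\Big(\frac xn,-\frac yn,0,-\frac vn\Big),\quad z_3=\Big(\frac{x^2}n,\frac{y^2}n,-f(u),-f(v)\Big),$$
where $0\le x,y,u,v<n$. Modulo 1, their sums are $(n-1)/2$, $-(n-1)/2$ and $(n-1)(2n-1)/6$. These generate a group of order $\gcd(n,6)$. ∎

## §3. The General Counting Theorem

Fix $K\ge1$. For each $n$ in an infinite set, let $(x_v)_{v\in I}$ be a family of $N$ points of $\mathbb Z^K$, with mean $\bar x$ and invertible covariance matrix $\Sigma$. We write $\mathbb E_v$ for the average over $I$, and put
$$p_v=\Sigma^{-1/2}(x_v-\bar x),\qquad\Gamma=2\pi\Sigma^{1/2}\mathbb Z^K,\qquad S=n\bar x,\qquad\kappa=\mathbb E_v\mathbb E_{v'}(p_v\cdot p_{v'})^3.$$
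Thus $V=(2\pi)^K(\det\Sigma)^{1/2}$. We make three assumptions:

(a) $|p_v|\le A$ for all $v$, with $A\ge1$ independent of $n$;

(b) $\det\Sigma\le e^{o(n)}$;

(c) for each $\eta>0$, $\ \limsup_n\,\sup\{|\mathbb E_ve^{iu\cdot p_v}|:\rho(u)\ge\eta\}<1$.

If $0\ne\gamma\in\Gamma$, the numbers $\gamma\cdot(p_v-p_{v'})$ lie in $2\pi\mathbb Z$ and are not all zero. Hence $|\gamma|\ge\pi/A$, so §2 applies and $V$ is bounded below. Constants may now depend on $K$, on $A$ and on the bounds in (c).

**Theorem 3.1.** *Assume (a), (b) and (c), and consider either case (M) or case (P). Let $\mathcal N$ be the number of bijections $\sigma:\Omega\to I$ such that $\sum_{c\in\ell}x_{\sigma(c)}=S$ for every $\ell\in\mathcal L$. If $S\notin b\mathbb Z^K$, then $\mathcal N=0$. Otherwise*
$$\mathcal N=(1+o(1))\,N!\;\omega^K\big((2\pi n)^K\det\Sigma\big)^{-d/2}\exp\Big(-\frac{q^2K}4-\frac{q\kappa}{12}\Big).$$

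**Proof.** We may assume that $S\in\mathbb Z^K$. Let $\sigma$ be uniform and put $X_\ell=\sum_{c\in\ell}p_{\sigma(c)}\in\Sigma^{-1/2}\mathbb Z^K$. The function
$$\varphi(\theta)=\mathbb E\,e^{i\sum_\ell\theta_\ell\cdot X_\ell}=\mathbb E\,e^{i\sum_ct_c\cdot p_{\sigma(c)}}$$
is well defined on $\mathbb T^{\mathcal L}$. Its integral for the Haar probability measure is $\mathcal N/N!$.

For $\theta\in U\otimes\mathbb R^K$ the exponent vanishes. For $\theta=z_j\otimes2\pi\Sigma^{1/2}k$ with $k\in\mathbb Z^K$, the exponential equals $\exp(-2\pi i\,(k\cdot S)\sum_\ell z_j(\ell))$, whatever $\sigma$ is. By Proposition 2.1(iii), the $X_\ell$ cannot all vanish unless $S\in b\mathbb Z^K$. We assume this condition from now on. Then $\varphi$ is invariant under translation by $Z$.

Let
$$\Lambda=\omega^K\big((2\pi n)^K\det\Sigma\big)^{-d/2}=\omega^K\big((2\pi/n)^{K/2}/V\big)^d.$$
Since $|\mathcal L|=d+O(1)$, assumption (b) gives
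$$\Lambda=e^{o(n)}\big((2\pi/n)^{K/2}/V\big)^{|\mathcal L|}.\tag{3.1}$$
For $\varepsilon>0$, put
$$\mathcal B=\{\theta\in H\otimes\mathbb R^K:|\theta_\ell|\le\varepsilon\text{ for all }\ell\},\qquad\mathcal R=Z+\mathcal B\subset\mathbb T^{\mathcal L}.$$
As $\kappa$ is bounded, the theorem results from the following two statements, proved below. ∎

**Sublemma 3.2.** *For fixed small $\varepsilon$, we have $\int_{\mathcal R}\varphi=\Lambda\,\big(e^{-q^2K/4-q\kappa/12}+o(1)\big)$.*

**Sublemma 3.3.** *For fixed $0<\varepsilon<1$, we have $\int_{\mathbb T^{\mathcal L}\setminus\mathcal R}|\varphi|=o(\Lambda)$.*

**Proof of Sublemma 3.2.** If two points of $\mathcal B$ differ by an element of $Z$, the values of $t$ on their difference are small and congruent modulo $\Gamma$, hence equal. The difference then lies in both $U\otimes\mathbb R^K$ and $H\otimes\mathbb R^K$, so it is zero. Therefore
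$$\int_{\mathcal R}\varphi=J^KV^{-d}\int_{\mathcal B}\varphi(\theta)\,d\theta,$$
where $d\theta$ is Lebesgue measure. Write $\varphi=e^{-Q/2}\Phi$, and let $\theta$ now be Gaussian on $H\otimes\mathbb R^K$ with density proportional to $e^{-Q/2}$. The spectrum of $Q$ found in §2 gives
$$\int_{\mathcal R}\varphi=(1+o(1))\,\Lambda\;\mathbb E\,(1_{\mathcal B}\Phi).\tag{3.2}$$

The same description shows that we can realize $\theta$ as
$$\theta_\ell=n^{-1/2}g_\ell+r_\ell,\qquad|r_\ell|\le CY/n.$$
Here the $g_\ell$ are independent standard Gaussian vectors in $\mathbb R^K$, and $Y$ is the norm of the projection of $g$ onto the kernel and the exceptional eigenspaces of $Q$. These spaces have bounded dimension. In particular $\mathbb P(\theta\in\mathcal B)\to1$.

Put $\tilde t_c=t_c-\bar t$. On $\mathcal B$ we apply Proposition 1.2 to the $N\times N$ matrix $a_{cv}=\tilde t_c\cdot p_v$. It satisfies $\Pi a=0$ and $N\langle a^2\rangle=Q(\theta)$.

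*Uniform integrability.* Let $W=n\sum_\ell|\theta_\ell|^4$. Then $N\langle a^4\rangle\le CW$, so $|\Phi|\le2e^{CW}$ on $\mathcal B$, with $C$ independent of $\varepsilon$. We claim that $\mathbb E(1_{\mathcal B}|\Phi|^2)$ is bounded if $\varepsilon$ is small.

The event $Y>\varepsilon n$ has probability $O(e^{-\varepsilon^2n^2/4})$, whereas $W\le4\varepsilon^4n^2$ on $\mathcal B$. This event thus contributes $o(1)$. On the rest of $\mathcal B$ we have $|g_\ell|\le C\varepsilon\sqrt n$ and
$$W\le\frac8n\sum_\ell|g_\ell|^4+C\varepsilon^2Y^2.$$
For any fixed $C'$ and small enough $\varepsilon$, the expectation of $e^{C'\varepsilon^2Y^2}$ is bounded, and
$$\mathbb E\big(e^{C'|g_\ell|^4/n}\,1_{\{|g_\ell|\le C\varepsilon\sqrt n\}}\big)\le1+O(1/n).$$
The claim follows from the Cauchy–Schwarz inequality and the independence of the $g_\ell$. It remains to evaluate $\Phi$ in probability.

*The quartic terms.* Let $s_c=n^{-1/2}\sum g_\ell$, summed over the $q$ lines of the parallel classes through $c$, and let $\bar s$ be the mean of the $s_c$. Then
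$$\tilde t_c=s_c-\bar s+(-1)^{x+y}s'+e_c.\tag{3.3}$$
The vectors $\bar s$ and $s'$ are $O_{\mathbb P}(1/n)$, and $s'$ occurs only in case (P) with $n$ even. The term $e_c$ occurs only in case (M), where it is the sum of $\theta_\ell(1_\ell(c)-1/n)$ over the two main diagonals. Thus $\sum_c|e_c|=O_{\mathbb P}(\sqrt n)$. All terms in (3.3) are $O_{\mathbb P}(n^{-1/2}\log n)$, uniformly in $c$.

Each $\sqrt n\,s_c$ is Gaussian with covariance $qI$, and is independent of all but $O(n)$ of the others. By Chebyshev's inequality, the empirical moments of $(\sqrt n\,s_c)$ of order at most four converge in probability to the Gaussian ones. By (3.3), so do those of $(\sqrt n\,\tilde t_c)$.

Let $m_4=\mathbb E_v|p_v|^4$. Note that $\langle(\Pi y)^2\rangle$ is the mean square of the row means of $y$, plus that of its column means, minus $\langle y\rangle^2$. Up to $o_{\mathbb P}(1)$, we obtain
$$N\langle a^4\rangle=3q^2m_4,\qquad N\langle(\Pi a^2)^2\rangle=q^2K(K+2)+q^2m_4-q^2K^2.$$
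The two quartic terms in Proposition 1.2 therefore contribute $-q^2K/4+o_{\mathbb P}(1)$. Its error terms are $o_{\mathbb P}(1)$, since $\|a\|_\infty\to0$ in probability.

*The cubic term.* Put $T(u)=\mathbb E_v(u\cdot p_v)^3$ and $w=\mathbb E_v|p_v|^2p_v$, so that $N\langle a^3\rangle=\sum_cT(\tilde t_c)$. Chebyshev's inequality gives
$$\sum_c\nabla T(s_c)=3qnw+o_{\mathbb P}(n),$$
and also $\sum_c(-1)^{x+y}\nabla T(s_c)=o_{\mathbb P}(n)$ for even $n$. By (3.3) and Taylor's formula,
$$\sum_cT(\tilde t_c)=\sum_c\Big(T(s_c)-\frac{3q}n\,w\cdot s_c\Big)+o_{\mathbb P}(1).$$

The summand is the projection of $T(s_c)$ onto the third Wiener chaos. Expand it multilinearly in the $g_\ell$. Terms involving different multisets of lines are orthogonal. There are $O(n^2)$ multisets occurring with at least two distinct lines. Each occurs in at most two cells and contributes variance $O(n^{-3})$. These terms are negligible, and we are left with
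$$N\langle a^3\rangle=n^{-1/2}\sum_\ell\big(T(g_\ell)-3w\cdot g_\ell\big)+o_{\mathbb P}(1),$$
where $\ell$ runs over the $qn$ lines of the parallel classes. The summands are independent and centred, with variance $6\kappa$ and bounded third absolute moments. Hence
$$\mathbb E\,e^{-iN\langle a^3\rangle/6}=e^{-q\kappa/12}+o(1).$$
Together with (3.2), the quartic terms and uniform integrability, this proves the sublemma. ∎

For Sublemma 3.3 we obtain decay by exchanging entries in pairs. This is a familiar device for permutation statistics (cf. [Ro]).

**Lemma 3.4.** *There is $\beta>0$ such that the following holds for large $n$. Let $(c_j,c_j')$, $j\le r$, be disjoint pairs of cells with $r\le\beta N$, and let $R\subset\Omega$ be disjoint from them. Then*
$$|\varphi(\theta)|\le\exp\Big(-\beta\sum_j\rho(t_{c_j}-t_{c_j'})^2\Big)\;\max_{I'}\Big|\mathbb E\,e^{i\sum_{c\in R}t_c\cdot p_{\sigma'(c)}}\Big|,$$
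*where $I'\subset I$ has $|R|$ elements and $\sigma':R\to I'$ is a uniform bijection.*

**Proof.** Condition on the unordered sets $\{\sigma(c_j),\sigma(c_j')\}$, and on the values of $\sigma$ outside $R$ and the pairs. The orders within the pairs and the restriction of $\sigma$ to $R$ are then independent and uniform. Put
$$f_u(v,v')=\sin^2\big(\tfrac12u\cdot(p_v-p_{v'})\big).$$
The $j$-th pair contributes a factor of modulus $(1-f_u)^{1/2}\le1-f_u/2$, evaluated at its two labels, with $u=t_{c_j}-t_{c_j'}$.

We have $f_u\le A^2\rho(u)^2$. Moreover
$$\mathbb E_v\mathbb E_{v'}f_u=\tfrac12\big(1-|\mathbb E_ve^{iu\cdot p_v}|^2\big)\ge\beta_1\rho(u)^2$$
for some $\beta_1>0$. For $\rho(u)\le1/(2A)$ this follows from (a), since the $p_v$ have covariance $I$. For the other $u$ it follows from (c).

Now reveal the labels one pair at a time. The labels already used exclude at most $4\beta N^2$ ordered pairs. So the conditional mean of the next $f_u$ is at least $(\beta_1-4\beta A^2)\rho(u)^2$, which exceeds $2\beta\rho(u)^2$ for small $\beta$. Multiplying the resulting bounds proves the lemma. ∎

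**Proof of Sublemma 3.3.** Apply Lemma 3.4 with $R=\emptyset$. A random pair of distinct cells has $\mathbb E\rho(t_c-t_{c'})^2\ge\delta(\theta)^2$, so some choice of $r=\lfloor\beta N\rfloor$ disjoint pairs has total at least $r\delta(\theta)^2$. With Proposition 2.1(i), this gives
$$|\varphi(\theta)|\le\exp\big(-\beta_2n\operatorname{dist}(\theta,Z)^2\big)\tag{3.4}$$
for some $\beta_2>0$. The torus $\mathbb T$ has a $1/n$-net with $O(Vn^K)$ points. By Proposition 2.1(ii) and (b), $Z$ therefore has a $1$-net $Z_0$ with $e^{o(n)}$ points.

*Points far from $Z$.* If $\operatorname{dist}(\theta,Z)>L\ge1$, then (3.4) implies
$$|\varphi(\theta)|\le e^{-\beta_2nL^2/2}\sum_{z\in Z_0}e^{-\beta_2n|\theta-z|_\rho^2/8}.$$
Each summand has integral at most $\big((Cn^{-K/2}+Ve^{-\beta_2n/8})/V\big)^{|\mathcal L|}$. By (b) and (3.1), these points contribute at most $C^ne^{-\beta_2nL^2/2}\Lambda$. We fix $L$ so that this is $o(\Lambda)$.

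*The remaining points.* Both $\varphi$ and $\mathcal R$ are $Z$-invariant. At the cost of a factor $|Z_0|$, we may thus assume that $|\theta|_\rho\le L+1$ and $\theta\notin\mathcal R$. The orthogonal projection onto $H$ has norm at most 6 for the supremum norm. So some line $\ell_0$ has $\rho(\theta_{\ell_0})>\varepsilon/6$, since otherwise $\theta\in\mathcal R$.

Let $\eta<\varepsilon/100$ be a small constant, to be chosen last. Call $\ell$ *bad* if $\rho(\theta_\ell)>\eta$. There are $O_\eta(1)$ bad lines. Let $\theta^\circ_\ell$ be zero on the bad lines and the small lift of $\theta_\ell$ on the others, and put $t^\circ=t(\theta^\circ)$. Then $|t_c^\circ|\le4\eta$ and $\sum_\ell|\theta_\ell^\circ|^2\le(L+1)^2$.

Take $\lfloor n/2\rfloor$ cells of $\ell_0$ lying on no other bad line, and pair them with cells lying on no bad line. Each pair has $\rho(t_c-t_{c'})\ge\varepsilon/12$. Let $R$ be the set of unpaired cells lying on no bad line. Then $|R|=N-O_\eta(n)$ and $t=t^\circ$ on $R$.

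The mean $t_R$ of $t^\circ$ on $R$ is $O_L(n^{-1/2})$. Since two lines share at most two cells, the sum of $|t_c^\circ|^2$ along a bad line is at most $8(L+1)^2$. Consequently
$$\sum_{c\in R}|t_c^\circ-t_R|^2\ge Q(\theta^\circ)-16\eta^2n-O_\eta(1).$$

For any $I'$ as in Lemma 3.4, the family $(p_v)_{v\in I'}$ has covariance $I+O_\eta(1/n)$. Let $p'$ be its mean. We apply Proposition 1.2 to the matrix $(t_c^\circ-t_R)\cdot(p_v-p')$, whose entries are at most $16A\eta$ in modulus. The centring changes only the phase of the expectation. Since $Q(\theta^\circ)\le2n(L+1)^2$, Lemma 3.4 yields
$$|\varphi(\theta)|\le\exp\big(-\tfrac12Q(\theta^\circ)-\beta_3\varepsilon^2n+C_L\eta^2n+o(n)\big),\tag{3.5}$$
where $\beta_3>0$ and $C_L$ do not depend on $\eta$.

Fix the set of bad lines, which can be done in $n^{O_\eta(1)}$ ways. The restriction of $Q$ to the other coordinates is non-negative, and by interlacing all but $O(1)$ of its eigenvalues equal $n$. The Lebesgue integral of $e^{-Q/2}$ over the ball of radius $L+1$ is thus at most $n^{O_\eta(1)}(2\pi/n)^{K|\mathcal L|/2}$. The bad coordinates range over a set of volume $V^{O_\eta(1)}=e^{o(n)}$. By (3.1) and (3.5), the total contribution is at most
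$$\Lambda\exp\big(-\beta_3\varepsilon^2n+C_L\eta^2n+o(n)\big).$$
This is $o(\Lambda)$ if $\eta$ is small enough. ∎

## §4. Applications to Multimagic Squares and Primes

Let $L_1,L_2,\dots$ be the orthonormal Legendre polynomials on $[0,1]$, with $L_j$ of degree $j$. Put
$$\kappa_K=\int_0^1\!\!\int_0^1\Big(\sum_{j=1}^KL_j(s)L_j(s')\Big)^3ds\,ds',\qquad\lambda_K=\prod_{j=1}^K\frac{(2j)!\,(2j+1)!}{2\pi\,(j!)^2}.$$
For instance $\kappa_1=0$, $\kappa_2=688/245$ and $\lambda_1=6/\pi$.

**Theorem 4.1.** *Fix $K\ge1$ and one of the cases (M), (P). Call $n$ admissible if it satisfies (0.3) and if, in case (P), the stronger inequality $p^a>K+1$ holds for those of the primes $2,3$ that divide $n$. Consider the arrangements of $1,\dots,n^2$ for which, for each $j\le K$, the $j$-th powers have the same sum on all lines of $\mathcal L$. For large inadmissible $n$ there are none. As $n\to\infty$ through admissible values, their number is*
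$$(1+o(1))\,(n^2)!\;\omega^K\Big(\frac{\lambda_K}{n^{K(2K+3)}}\Big)^{d/2}\exp\Big(-\frac{q^2K}4-\frac{q\kappa_K}{12}\Big).$$

The case $K=1$ is (0.1) and (0.2).

**Proof.** The property is unchanged by a translation of the entries or by a change of basis of the polynomials of degree at most $K$. So we take
$$x_v=\Big(\binom v1,\dots,\binom vK\Big),\qquad0\le v<N.$$
The rows partition the square, so the common line sum must be $S$. Its coordinates are $\frac1n\binom Nm$ for $2\le m\le K+1$.

Let $p$ divide $n$ with exact exponent $a\ge1$. From $\binom Nm=\frac Nm\binom{N-1}{m-1}$ we get
$$\operatorname{ord}_p\binom Nm\ge2a-\operatorname{ord}_pm,$$
with equality when $m\le p^{2a}$. Testing $m=p^{a+1}$, or $m=p^a$ if $p\mid b$, shows that $S\in b\mathbb Z^K$ exactly when $n$ is admissible.

The covariance matrix of $((v/N)^j)_{j\le K}$ differs by $O(1/N)$ from that of $(s^j)_{j\le K}$ on $[0,1]$. This gives (a) and $\kappa\to\kappa_K$. The monic Legendre polynomial of degree $j$ on $[0,1]$ has squared norm $(j!)^4/((2j)!\,(2j+1)!)$. Hence
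$$\det\Sigma=(1+O(n^{-2}))\prod_{j=1}^K\frac{(j!)^2\,n^{4j}}{(2j)!\,(2j+1)!}.$$
This proves (b). Since $d=O(n)$, it also turns the formula of Theorem 3.1 into the stated one.

It remains to check (c). Suppose that $|\mathbb E_ve^{iu\cdot p_v}|\to1$ along a sequence. We must show that $\rho(u)\to0$. We can write $u\cdot p_v=2\pi f(v)+\text{const}$, where $f$ is a real polynomial of degree at most $K$ with $\mathbb E_v\operatorname{dist}(f(v),\mathbb Z)\to0$.

Given $v$, average the identity
$$f(v)=\sum_{j=1}^{K+1}(-1)^{j+1}\binom{K+1}jf(v+jh)$$
over $1\le|h|\le N/(2K+4)$, with the sign of $h$ chosen so that all the points stay in $[0,N)$. This shows that $\max_v\operatorname{dist}(f(v),\mathbb Z)\to0$.

Let $f_0(v)$ be the integer nearest to $f(v)$. Its differences of order $K+1$ are integers tending to zero, so they eventually vanish. Thus $f_0$ is an integer combination of the $\binom vj$ with $0\le j\le K$, and there is $\gamma\in\Gamma$ with $\gamma\cdot p_v=2\pi f_0(v)+\text{const}$. Finally $|u-\gamma|$ is $2\pi$ times the standard deviation of $f-f_0$, which tends to zero. ∎

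Theorem 3.1 applies equally to entries with no algebraic structure.

**Corollary 4.2.** *For all large $n$, the first $n^2$ odd primes can be arranged in a square with equal row, column and main diagonal sums if and only if their total is $n$ times an integer of the same parity as $n$.*

**Proof.** Take $K=1$ and the points $(p-1)/2$. The stated condition is then $S\in\mathbb Z$. Let $X$ be the largest of the primes. By the prime number theorem, the numbers $p/X$ become uniformly distributed in $[0,1]$, which gives (a) and (b).

Condition (c) asks that $|\mathbb E_pe^{2\pi i\alpha p}|$ stay away from 1 whenever $X\operatorname{dist}(2\alpha,\mathbb Z)$ stays away from 0. We use the estimates of Vinogradov and Siegel–Walfisz (see [V, Ch. 3]). For a suitable constant $B$, this average is uniformly $o(1)$ unless $\alpha=j/k+\xi$ with $\gcd(j,k)=1$, $k\le\log^BX$ and $|\xi|\le X^{-1}\log^BX$. In that case its modulus is at most $\frac12+o(1)$ if $k\ge3$, and equals $|\int_0^1e^{2\pi i\xi Xs}ds|+o(1)$ if $k\le2$. This proves (c), and Theorem 3.1 applies. ∎
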